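\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\pf}{\noindent{\bf Proof}.\ }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Arithmetic progressions in sets with small unbalanced sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $A$ and $B$ are finite subsets of an abelian group, $B$ is large, and $|A+B|\leq |A||B|^c$, then almost all of $A$ splits into sets $A'$ with $|A'|\geq |B|^{1-\epsilon}$ and $|A'+A'|\leq |A'|^{1+\epsilon}$. Here $c>0$ depends on $\epsilon$ only, and $A$ may be arbitrarily large compared with $B$. It follows that if $A\subset\F_p^n$ has no 3-term arithmetic progression, then $|A+B|\geq |A||B|^{c_p}$ for every set $B$.
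\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Freiman \cite{FR} and Szemer\'edi \cite{SZ}, a large set of integers with $|A+A|\leq K|A|$ contains long arithmetic progressions. Ruzsa \cite{RU} made this quantitative, Balog and Szemer\'edi \cite{BSZ} extended it to sums along a dense graph, and Solymosi \cite{SO} derived their result from the removal lemma. In all these results the two summands have comparable sizes. In this paper we ask what the inequality
\[
|A+B|\leq K|A|
\]
says about $A$ when $B$ is arbitrarily small compared with $A$.

The standard tools here are Pl\"unnecke's inequality and the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35]{TV}. The usual argument looks for a place where iterated sumsets grow slowly, and it loses a power of $|A|/|B|$. For $K$ a power of $|B|$, it is useful only when $|A|\leq |B|^{O(1)}$. Beyond this range $B$ may have no additive structure at all. For example, if $B$ is the set of unit vectors in $\Z^r$ and $A$ is its $r$-fold sumset, then $|A+B|<2|A|$. We show that the larger set has structure nevertheless, with polynomial bounds which do not involve $|A|$.

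\begin{theorem}\label{main}
For every $\epsilon>0$ there are $c>0$ and $n_0$ such that the following holds in every abelian group. If $|B|\geq n_0$ and $|A+B|\leq |A||B|^c$, then all but at most $|A||B|^{-c}$ elements of $A$ can be partitioned into sets $A'$ satisfying
\[
|A'|\geq |B|^{1-\epsilon}\quad\text{and}\quad |A'+A'|\leq |A'|^{1+\epsilon}.
\]
\end{theorem}

So a power saving for the doubling of all large subsets of $A$ gives a power saving for the sum of $A$ with any large set. The main application is the following.

\begin{theorem}\label{cap}
For every odd prime $p$ there is a $c_p>0$ such that, if $A\subset\F_p^n$ contains no 3-term arithmetic progression, then
\[
|A+B|\geq |A||B|^{c_p}\quad\text{for every } B\subset\F_p^n .
\]
\end{theorem}

The case $B=\F_p^n$ is, apart from the exponent, the theorem of Ellenberg and Gijswijt \cite{EG}, which we use in the proof. We also get a theorem of Freiman type for the larger summand, and a result for the integers.

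\begin{theorem}\label{subspace}
For every prime $p$ and $\epsilon>0$ there are $c>0$ and $n_0$ such that, if $A,B\subset\F_p^n$ are nonempty, $|B|\geq n_0$ and $|A+B|\leq|A||B|^c$, then some affine subspace $V$ satisfies $|V|\geq |B|^{1-\epsilon}$ and $|A\cap V|\geq |V|^{1-\epsilon}$.
\end{theorem}

\begin{theorem}\label{integers}
For every $k$ there are $c>0$ and $n_0$ such that, if $A,B\subset\Z$ are nonempty, $|B|\geq n_0$ and $|A+B|\leq|A||B|^c$, then $A+A$ contains a $k$-term arithmetic progression.
\end{theorem}

For $B=A$, Theorem \ref{subspace} follows from the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{G1,G2}, and Theorem \ref{integers} is due to Croot, Ruzsa and Schoen \cite{CRS}. We know of no earlier version of Theorems \ref{main}--\ref{integers} without a restriction on $|A|$.

The examples in Section 7 show that in Theorem \ref{integers} one cannot replace $A+A$ by $A$, and that Theorems \ref{main}, \ref{cap} and \ref{integers} fail for sums along a dense graph. We do not know whether a \emph{bounded} $K$ forces progressions in a set of integers $A$ itself. Our constants are poor: in Theorem \ref{main}, $1/c$ is triply exponential in a power of $1/\epsilon$.

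The proof uses entropy. A sum of $j$ random elements of $B$ can be translated back into $A$, and by Pl\"unnecke's inequality the translation need carry only $j\log K$ units of information about the sum. This is too much, since $j$ may be as large as $|B|$. The key point (Lemma \ref{descent}) is that, after a suitable conditioning, the amounts of information per step are summable over all dyadic $j$, with total $O(\log K)$. The entropy $\log|B|$ is distributed over the same scales, and we find a scale where it dominates.

The two operations of Section 2 are those of Ar{\i}kan's polarization \cite{AR}, and identity (\ref{second}) is a case of the fibring identity of \cite{G1}. Cohen \cite{CO} applied these operations to sets of large doubling in $\F_2^n$. In Lemma \ref{cost} we use an inequality from the theory of common information, see \cite{HRSV}.

\section{Sums and fibres}

Throughout, $G$ is an abelian group, sets are finite, random variables take finitely many values, and logarithms are natural. We write $H$ for entropy and $I$ for mutual information. Given $0<\delta<1$, fix a positive integer $q$ with $(q+1)^{1/q}\leq 1+\delta$, and put
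\[
m=2^q,\qquad N=2^m .
\]

A \emph{conditioned variable} is a pair $\bY=(Y;\Omega)$ of random variables, where $Y$ takes values in $G$. Its entropy is $H(\bY)=H(Y\mid\Omega)$. If $(Y';\Omega')$ is an independent copy, then the \emph{sum} and the \emph{fibre} of $\bY$ are
\[
\sigma\bY=(Y+Y';\ \Omega,\Omega'),\qquad
\varphi\bY=(Y;\ Y+Y',\Omega,\Omega').
\]
Put $D(\bY)=H(\varphi\bY)$. Then $0\leq D(\bY)\leq H(\bY)\leq H(\sigma\bY)$, and by the chain rule
\begin{equation}\label{first}
H(\sigma\bY)+H(\varphi\bY)=2H(\bY).
\end{equation}

Take a $2^a\times 2^b$ array of independent copies of $\bY$. Let $R$ be the vector of row sums, $C$ the vector of column sums, $T$ the sum of all entries, and $\vec\Omega$ the list of all the conditions. Define
\[
J_{a,b}(\bY)=I(R;C\mid T,\vec\Omega),\qquad E(\bY)=J_{1,1}(\bY).
\]
In a $2\times2$ array we have $H(C_1\mid T,\vec\Omega)=D(\sigma\bY)$ and $H(C_1\mid R,\vec\Omega)=H(\sigma\varphi\bY)$. Hence $E(\bY)=D(\sigma\bY)-H(\sigma\varphi\bY)$. In particular $D(\sigma\bY)\geq H(\sigma\varphi\bY)\geq D(\bY)$. Applying (\ref{first}) to $\varphi\bY$ we also get
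\begin{equation}\label{second}
D(\sigma\bY)+D(\varphi\bY)=2D(\bY)+E(\bY).
\end{equation}
Larger arrays are controlled by the quantity
\[
\cE(\bY)=9^m\sum_{0\leq l<2m}E(\sigma^l\bY).
\]

\begin{lemma}\label{array}
If $1\leq a,b\leq m$, then $J_{a,b}(\bY)\leq\cE(\bY)$.
\end{lemma}

\pf Cut a $2^a\times2^{b+1}$ array into a left and a right half, with row sums $R',R''$, column sums $C',C''$ and totals $T',T''$. Omitting $\vec\Omega$ from the notation, we have
\begin{align*}
I(R;C\mid T)&=I(R;T'\mid T)+I(R;C\mid T',T'')\\
&\leq I(R;T'\mid T)+I(R',R'';C',C''\mid T',T'').
\end{align*}
The vectors $R',R''$ form a $2^a\times2$ array of copies of $\sigma^b\bY$, and the two halves are independent. Therefore
\[
J_{a,b+1}(\bY)\leq J_{a,1}(\sigma^b\bY)+2J_{a,b}(\bY).
\]
Since $J_{a,b}=J_{b,a}$, induction on $a+b$ gives
\[
J_{a,b}(\bY)\leq 3^{a+b-2}\max_{0\leq l\leq a+b-2}E(\sigma^l\bY),
\]
and the lemma follows. \eop

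Now take $N$ independent copies $(Y_t;\Omega_t)$ of $\bY$, indexed by $t\in\{0,1\}^m$. Write
\begin{equation}\label{W}
\vec Y=(Y_t)_t,\qquad T=\sum_tY_t,\qquad W=(T,\vec\Omega).
\end{equation}
For $1\leq r\leq m$ define a linear form on $G^N$ by
\[
\Lambda_r(y)=\sum_t(t_1+\dots+t_r)\,y_t .
\]
The next lemma says that, given $W$, one of these forms has small doubling.

\begin{lemma}\label{doubling}
Suppose that $D(\bY)>0$. There is an $r\leq m/2$ such that $U=\Lambda_r(\vec Y)$, $U'=\Lambda_{2r}(\vec Y)-U$ and $u=H(U\mid W)$ satisfy
\begin{gather*}
H(U'\mid W)=u\geq D(\bY),\\
H(U+U'\mid W)\leq(1+\delta)u,\qquad I(U;U'\mid W)\leq\cE(\bY).
\end{gather*}
\end{lemma}

\pf Put $u_r=H(\Lambda_r(\vec Y)\mid W)$. Choose two indices whose coefficients in $\Lambda_r$ are $0$ and $1$, and condition on all the other $Y_t$. This shows that $u_r\geq D(\bY)$.

Let $g(a)$ be the entropy, given $\vec\Omega$, of the sum of $a$ of the $Y_t$. The difference $g(a+1)-g(a)$ is the conditional mutual information between a sum of $a+1$ terms and one of its terms. It does not increase with $a$, so $g$ is concave (see \cite{KV}). If $V$ is the sum of $a$ of the $Y_t$, then
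\[
H(V\mid W)=g(a)+g(N-a)-g(N)\leq 2g(N/2)-g(N)=u_1 .
\]
Writing the coefficients of $\Lambda_m$ in base two, we see that $\Lambda_m(\vec Y)$ is a function of $q+1$ such sums. Hence $u_m\leq(q+1)u_1$. By the choice of $q$, one of $r=1,2,4,\dots,2^{q-1}$ satisfies $u_{2r}\leq(1+\delta)u_r$.

The equality $H(U'\mid W)=u_r$ holds by symmetry. Finally, arrange the $Y_t$ in an array with rows indexed by $(t_1,\dots,t_r)$ and columns by $(t_{r+1},\dots,t_m)$. Then $U$ is a function of the row sums and $U'$ is a function of the column sums, so the last inequality follows from Lemma \ref{array}. \eop

\section{Translates of $A$}

In this section $A,B\subset G$ are nonempty and $|A+B|\leq K|A|$. We want to put the variable $U$ of Lemma \ref{doubling} into a translate of $A$ which is almost independent of it. We use Pl\"unnecke's inequality, in which $\ell B$ denotes the $\ell$-fold sumset.

\begin{theorem}\label{plunnecke}\cite{PL,TV}
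For every $\ell\geq1$ there is a nonempty $A_0\subset A$ with $|A_0+\ell B|\leq K^\ell|A_0|$.
\end{theorem}

Let $b_1,b_2,\dots$ be independent vectors, uniformly distributed on $B^N$, and let $S_j=b_1+\dots+b_j\in G^N$.

\begin{lemma}\label{descent}
Let $\Lambda:G^N\to G$ be a linear form whose coefficients are nonnegative integers with sum $\ell\geq1$. There are $G$-valued random variables $Z_j$ such that $(S_j,Z_j)$ is independent of $(b_{j+1},b_{j+2},\dots)$,
\[
\Lambda(S_j)\in Z_j+A,\qquad I(S_j;Z_j)\leq j\ell\log K,
\]
and
\begin{equation}\label{scales}
\sum_{i\geq0}2^{-i}\,I(S_{2^i};Z_{2^i}\mid S_{2^iN})\leq mN\ell\log K .
\end{equation}
\end{lemma}

\pf Take $A_0$ from Theorem \ref{plunnecke}. We define a Markov chain on $A_0$. Let $X_0$ be uniform on $A_0$ and independent of the $b_j$. In step $j$ we move to
\[
P_j=X_{j-1}+\Lambda(b_j),
\]
and then we draw $X_j$, using fresh randomness, from the conditional law of $X_{j-1}$ given $P_j$. Put $d_j=P_j-X_j$. Every $X_j$ is uniform on $A_0$, the rule is the same in every step, and $(d_j,P_j)$ has the same law as $(\Lambda(b_1),P_1)$. Let
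\[
V_j=d_1+\dots+d_j,\qquad Z_j=V_j-X_0 .
\]
Then $\Lambda(S_j)=Z_j+X_j\in Z_j+A$, and the independence is clear.

Let $\pi_j$ be the product of the law of $S_j$ and the law of $\Lambda(S_j)$. It is a measure on $G^N\times G$, and $\pi_j*\pi_{j'}=\pi_{j+j'}$. Let $\kappa(j)$ be the Kullback--Leibler divergence from $\pi_j$ of the law of $(S_j,V_j)$ given $X_0$, averaged over $X_0$. Since $b_1$ is independent of $X_0$,
\[
\kappa(1)=I(d_1;P_1)=I(\Lambda(b_1);P_1)=H(P_1)-H(X_0)\leq\ell\log K .
\]

We claim that for all $j,n\geq1$
\begin{equation}\label{blocks}
n\kappa(j)-\kappa(nj)\geq I(S_j;Z_j\mid S_{nj}).
\end{equation}
Cut the first $nj$ steps into $n$ blocks of length $j$, and record the increment of $(S,V)$ in each block. The starting point of a block is uniform on $A_0$, and it is determined by $X_0$ and the earlier increments. By the Markov property and the chain rule, the law of the $n$ increments given $X_0$ has average divergence exactly $n\kappa(j)$ from the product measure $\pi_j^{\otimes n}$.

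Now apply the chain rule in a different order. Reveal the total $(S_{nj},V_{nj})$ first, then $V_j$, then $S_j$, and then the rest. The first term is $\kappa(nj)$. Under $\pi_j^{\otimes n}$ the $S$-coordinates are independent of the $V$-coordinates, and they have their true joint law. So in the third term the reference measure is the true law of $S_j$ given $S_{nj}$, and this term equals
\[
I(S_j;X_0,V_j,V_{nj}\mid S_{nj})\geq I(S_j;Z_j\mid S_{nj}).
\]
The other terms are nonnegative. This proves (\ref{blocks}).

In particular $\kappa(j)\leq j\kappa(1)$. Revealing $V_j$ before $S_j$ in the definition of $\kappa(j)$, we get
\[
I(S_j;Z_j)\leq I(S_j;X_0,V_j)\leq\kappa(j)\leq j\ell\log K.
\]
Finally, put $k_i=2^{-i}\kappa(2^i)$, so that $0\leq k_i\leq\kappa(1)$. By (\ref{blocks}) with $n=N=2^m$, the $i$-th term of (\ref{scales}) is at most $N(k_i-k_{i+m})$. The sum of these is at most $N(k_0+\dots+k_{m-1})\leq mN\kappa(1)$. \eop

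Apply Lemma \ref{descent} to each of $\Lambda_1,\dots,\Lambda_m$, and let $\rho_i$ be the largest of the $m$ resulting values of $I(S_{2^i};Z_{2^i}\mid S_{2^iN})$. Each of the forms has $\ell\leq mN$, so
\begin{equation}\label{rho}
\sum_{i\geq0}2^{-i}\rho_i\leq m^3N^2\log K .
\end{equation}

With the notation (\ref{W}), we say that $\bY$ has \emph{cost at most $\zeta$} if for every $r\leq m$ there is a random variable $Z$ such that
\[
\Lambda_r(\vec Y)\in Z+A\quad\text{and}\quad I(\vec Y;Z\mid W)\leq\zeta .
\]
Let $\bB_0$ be a uniform element of $B$ with a constant condition, and let $\bB_i=\sigma^i\bB_0$. Thus $\bB_i$ is the sum of $2^i$ random elements of $B$.

\begin{lemma}\label{cost}
{\rm(a)} If $w$ is a word in $\sigma$ and $\varphi$ which contains $a$ letters $\sigma$, then $w\varphi\bB_i$ has cost at most $\rho_{i+a}$.

{\rm(b)} $\bB_i$ has cost at most $2\rho_i+\cE(\bB_i)$.
\end{lemma}

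\pf Fix $r$, and put $a=0$ in case (b). In both cases $\vec Y$ has the law of $S_j$, where $j=2^{i+a}$. Generate $Z$ from $\vec Y$ alone, according to the law of $Z_j$ given $S_j$. Then $\Lambda_r(\vec Y)\in Z+A$, and
\[
I(\vec Y;Z\mid W)=H(Z\mid W)-H(Z\mid\vec Y).
\]
If $R$ is the sum of $\vec Y$ and $N-1$ further independent copies of it, then $(\vec Y,Z,R)$ has the law of $(S_j,Z_j,S_{jN})$. Therefore
\begin{equation}\label{noise}
H(Z\mid R)-H(Z\mid\vec Y)\leq\rho_{i+a}.
\end{equation}
By data processing the same holds if fewer copies are added.

(a) Let $w\varphi\bB_i=(Y;\Omega)$. The condition $\Omega$ determines the sum of $Y$ and an independent copy of $Y$. Indeed, this is true after any application of $\varphi$, and it is preserved by $\sigma$. So $W$ determines the sum of $\vec Y$ and an independent copy of $\vec Y$, and (\ref{noise}) gives the result.

(b) Here we may take $W=T$. Put $\vec Y$ on the diagonal of an $N\times N$ array of independent copies of $\bB_i$, with row sums $R$, column sums $C$ and total $T^*$. Both $R$ and $C$ satisfy (\ref{noise}). Since $T^*-T$ is independent of $(T,Z)$,
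\begin{align*}
H(Z\mid T)\leq H(Z\mid T^*)&=H(Z\mid R)+I(R;Z\mid T^*)\\
&\leq H(Z\mid R)+I(R;C\mid T^*)+I(R;Z\mid C).
\end{align*}
The first term is at most $H(Z\mid\vec Y)+\rho_i$. The second is at most $\cE(\bB_i)$, by Lemma \ref{array}. The third is at most $H(Z\mid C)-H(Z\mid\vec Y)\leq\rho_i$, because $H(Z\mid R,C)\geq H(Z\mid\vec Y)$. \eop

\section{From entropy to sets}

We need the Balog--Szemer\'edi theorem with the polynomial bounds of Gowers. The form below follows from \cite[Theorem 2.29]{TV} and the Pl\"unnecke--Ruzsa inequalities.

\begin{theorem}\label{bsg}\cite{BSZ,GO}
There is an absolute constant $C_0$ with the following property. Let $X,Y\subset G$, $|X|,|Y|\leq n$ and $M\geq2$. If some $n^2/M$ or more pairs in $X\times Y$ have at most $n$ distinct sums, then there is an $X'\subset X$ with $|X'|\geq M^{-C_0}n$ and $|X'+X'|\leq M^{C_0}n$.
\end{theorem}

\begin{lemma}\label{sets}
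For every $\epsilon>0$ there are $0<\delta<1$ and $u_0$ with the following property. Let $u\geq u_0$, and let $U,U',Z,W$ be random variables, the first three with values in $G$, such that
\begin{equation}\label{good}
\begin{gathered}
H(U\mid W)=H(U'\mid W)=u,\qquad H(U+U'\mid W)\leq(1+\delta)u,\\
I(U;U'\mid W)\leq\delta u,\qquad I(U,U';Z\mid W)\leq\delta u,\qquad U\in Z+A .
\end{gathered}
\end{equation}
Then there is an $A'\subset A$ with $|A'|\geq e^{(1-\epsilon)u}$ and $|A'+A'|\leq|A'|^{1+\epsilon}$.
\end{lemma}

\pf Let $\gamma\leq1/20$ be small in terms of $\epsilon$, and put $\delta=\gamma^3$ and $Q=(W,Z)$. Let $L_1,L_2,L_3$ and $L$ be the negative logarithms of the conditional probabilities, given $Q$, of the observed values of $U$, $U'$, $U+U'$ and $(U,U')$. By (\ref{good}),
\begin{gather*}
(1-\delta)u\leq\Ex L_1\leq u,\qquad \Ex L_2\leq u,\\
\Ex L_3\leq(1+\delta)u,\qquad \Ex L\geq(2-2\delta)u.
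\end{gather*}
For $1\leq a<b\leq3$ put $\xi_{ab}=L_a+L_b-L$. The three expectations $\Ex\xi_{ab}$ add up to at most $8\delta u$. Any two of $U,U',U+U'$ determine $(U,U')$, so $\Ex e^{-\xi_{ab}}\leq1$. Hence the negative part of $\xi_{ab}$ has mean at most $1$, and
\[
\Delta=|\xi_{12}|+|\xi_{13}|+|\xi_{23}|\quad\text{satisfies}\quad\Ex\Delta\leq8\delta u+6 .
\]

Let $\mathcal{G}$ be the event that $L_1\geq(1-2\gamma)u$ and $\Delta\leq\gamma L_1$. Outside $\mathcal G$ we have $L_1\leq(1-2\gamma)u+\Delta/\gamma$. Therefore, for large $u$,
\[
\Ex(L_11_{\mathcal G})\geq(2\gamma-\gamma^3-8\gamma^2)u-6/\gamma\geq2 .
\]
Since $\sum\lambda^{-2}<2$, there is an integer $\lambda\geq(1-2\gamma)u$ such that the event
\[
\mathcal{G}\cap\{\lambda-1<L_1\leq\lambda\}
\]
has probability at least $\lambda^{-3}$. Fix a value of $Q$ for which its conditional probability is at least $\lambda^{-3}$. On this event,
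\begin{gather*}
L_2=L_1+\xi_{23}-\xi_{13}\leq(1+\gamma)\lambda,\qquad
L_3=L_1+\xi_{23}-\xi_{12}\leq(1+\gamma)\lambda,\\
L=2L_1+\xi_{23}-\xi_{13}-\xi_{12}\geq(2-\gamma)\lambda-2 .
\end{gather*}
So each of $U,U',U+U'$ takes at most $n=e^{(1+\gamma)\lambda}$ values on it, while $(U,U')$ takes at least $\lambda^{-3}e^{(2-\gamma)\lambda-2}\geq n^{2-4\gamma}$ values. The values of $U$ lie in a single translate of $A$, as $Z$ is fixed. By Theorem \ref{bsg} there is an $A'\subset A$ with $|A'|\geq n^{1-4C_0\gamma}$ and $|A'+A'|\leq n^{1+4C_0\gamma}$. Since $n\geq e^{(1-2\gamma)u}$, this is enough if $\gamma$ is small. \eop

\section{Finding a good scale}

\noindent{\bf Proof of Theorem \ref{main}.} It is enough to find a $c$ for which the hypothesis gives one set $A'$. Indeed, suppose that $|A+B|\leq|A||B|^{c/2}$. Then every $A^*\subset A$ with $|A^*|\geq|A||B|^{-c/2}$ satisfies $|A^*+B|\leq|A^*||B|^{c}$. So we can remove sets $A'$ one by one, and the theorem follows with $c/2$ in place of $c$.

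Take $\delta$ and $u_0$ from Lemma \ref{sets}, and $m,N$ as in Section 2. Put
\[
\Gamma=36^m,\quad \eta=\frac{\delta}{8\Gamma},\quad M=\frac4\eta,\quad
s_0=\lceil\eta^{-2}\rceil,\quad i_1=\lceil2M/\delta\rceil,
\]
and choose $c>0$ so that
\begin{equation}\label{c}
2^{s_0+i_1}m^3N^2c\leq\delta\eta/4 .
\end{equation}
Let $h=\log|B|\geq u_0$ and $K=|B|^c$. We have to find variables which satisfy (\ref{good}) with some $u\geq h$.

Write $H_i=H(\bB_i)$ and $D_i=D(\bB_i)$. Both sequences are nondecreasing, and $H_0=h$. Also $D_i\leq H_i\leq|B|\log(2^i+1)$, so the series below converge.

Suppose first that $H_{i_1}\leq2Mh$. Then $H_{i+1}-H_i\leq\delta h$ for some $i<i_1$. Let $U$ be the first coordinate of $S_{2^i}$, and take $Z=Z_{2^i}$ from Lemma \ref{descent}, applied to this coordinate. Then $I(U;Z)\leq2^{i_1}ch\leq\delta h$. If $U'$ is a copy of $U$ independent of $(U,Z)$ and $W$ is constant, then (\ref{good}) holds with $u=H_i\geq h$.

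From now on let $H_{i_1}>2Mh$. By Lemma \ref{doubling}, it is enough to find a conditioned variable $\bY$, of cost at most $\zeta$, such that
\begin{equation}\label{goal}
D(\bY)\geq h+\frac{\cE(\bY)+\zeta}{\delta}.
\end{equation}
By (\ref{first}) we have $H_{i+1}=2H_i-D_i$, and hence
\[
2^{1-i_1}H_{i_1}=\sum_{i\geq i_1}2^{-i}D_i .
\]
The terms with $D_i<Mh$ contribute at most $2^{1-i_1}Mh$, which is less than half of the sum. So there is a first index $i_0$ with $D_{i_0}\geq Mh$, and
\[
\Sigma=\sum_{i\geq i_0}2^{-i}D_i\geq2^{-i_1}h .
\]
From the choice of $i_0$, and from (\ref{rho}) and (\ref{c}), we get
\begin{equation}\label{small}
\sum_{i\geq i_0}2^{-i}h\leq\frac{\eta\Sigma}4,\qquad
2^{s_0}\sum_{i\geq0}2^{-i}\rho_i\leq\frac{\delta\eta\Sigma}4 .
\end{equation}
There are two cases, according to the size of
\[
\Theta=\sum_{i\geq i_0}2^{-i}D(\varphi\bB_i).
\]

\emph{Case 1: $\Theta\leq\eta\Sigma$.} By (\ref{second}), $E(\bB_i)=D_{i+1}-2D_i+D(\varphi\bB_i)$. The weighted sum of the first two terms telescopes, and we get
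\[
\sum_{i\geq i_0}2^{-i}E(\bB_i)=\Theta-2^{1-i_0}D_{i_0}\leq\eta\Sigma .
\]
Consequently
\[
\sum_{i\geq i_0}2^{-i}\cE(\bB_i)\leq9^m\sum_{l<2m}2^l\eta\Sigma\leq\Gamma\eta\Sigma=\frac{\delta\Sigma}8 .
\]
By Lemma \ref{cost}(b), $\bB_i$ has cost at most $\zeta_i=2\rho_i+\cE(\bB_i)$. Using (\ref{small}),
\[
\sum_{i\geq i_0}2^{-i}\Big(h+\frac{\cE(\bB_i)+\zeta_i}\delta\Big)
\leq\Big(\frac\eta4+\frac14+\frac\eta2\Big)\Sigma<\sum_{i\geq i_0}2^{-i}D_i .
\]
So some $\bB_i$ satisfies (\ref{goal}).

\emph{Case 2: $\Theta>\eta\Sigma$.} For a function $f$ of conditioned variables put
\[
\langle f\rangle_s=\sum_{i\geq i_0}2^{-i}\,2^{-s}\sum_{w\in\{\sigma,\varphi\}^s}f(w\varphi\bB_i).
\]
The identities (\ref{first}) and (\ref{second}) give
\[
\langle H\rangle_s=\Sigma,\qquad\langle D\rangle_0=\Theta,\qquad
\langle D\rangle_{s+1}=\langle D\rangle_s+\tfrac12\langle E\rangle_s .
\]
As $E\geq0$ and $D\leq H$, it follows that $\langle D\rangle_s>\eta\Sigma$ for every $s$, and that $\sum_s\langle E\rangle_s\leq2\Sigma$. Moreover $\langle E\circ\sigma^l\rangle_s\leq2^l\langle E\rangle_{s+l}$, so $\sum_s\langle\cE\rangle_s\leq2\Gamma\Sigma$. Fix an $s<s_0$ with
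\[
\langle\cE\rangle_s\leq2\Gamma\Sigma/s_0\leq\delta\eta\Sigma/4 .
\]
To the term $w\varphi\bB_i$ assign the cost $\zeta=\rho_{i+a}$ given by Lemma \ref{cost}(a). Here $a<s_0$, so by (\ref{small}) the weighted sum of the costs satisfies $\langle\zeta\rangle_s\leq\delta\eta\Sigma/4$. Altogether
\[
\Big\langle h+\frac{\cE+\zeta}\delta\Big\rangle_s\leq\frac34\eta\Sigma<\langle D\rangle_s ,
\]
and one of the variables $w\varphi\bB_i$ satisfies (\ref{goal}). \eop

\section{Progressions and subspaces}

In the next three proofs $A'$ is one of the sets given by Theorem \ref{main}, applied with a parameter $0<\epsilon_1\leq1/2$, and $M=|A'|^{\epsilon_1}$. By the Pl\"unnecke--Ruzsa inequality \cite{TV}, $|aA'-bA'|\leq M^{a+b}|A'|$. We use two further results. The first was proved by the method of Croot, Lev and Pach \cite{CLP}.

\begin{theorem}\label{eg}\cite{EG}
For every odd prime $p$ there is a $0<\theta<1$ such that a subset of $\F_p^d$ with no 3-term arithmetic progression has at most $3p^{(1-\theta)d}$ elements.
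\end{theorem}

\begin{theorem}\label{pfr}\cite{G1,G2}
For every prime $p$ there is a $C_p$ such that, if $X\subset\F_p^n$ is nonempty and $|X+X|\leq M|X|$, then $X$ is covered by at most $(2M)^{C_p}$ cosets of a subspace of size at most $|X|$.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{cap}.} We may assume that $A$ is nonempty. Take $\epsilon_1=\theta/4$, and suppose that $|B|$ is large and $|A+B|\leq|A||B|^c$. We follow Ruzsa's modelling argument \cite{RU}. Let $d$ be minimal with $p^d\geq|2A'-2A'|$. For a random linear map to $\F_p^d$, the expected number of nonzero elements of $2A'-2A'$ in the kernel is less than one. Choose a map for which there are none. It is injective on $A'$, and the image of $A'$ has no 3-term progression. By Theorem \ref{eg},
\[
|A'|\leq3(pM^4|A'|)^{1-\theta}\leq3p|A'|^{1-\theta^2}.
\]
This is false for large $|B|$, since $|A'|\geq|B|^{1/2}$.

It remains to treat bounded $|B|\geq2$. For $b\neq0$, the set $A$ splits into maximal progressions of difference $b$, each with at most two terms. So $|A+B|\geq\frac32|A|$, and it is enough to decrease $c$. \eop

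\noindent{\bf Proof of Theorem \ref{subspace}.} By Theorem \ref{pfr} there is an affine subspace $V$ with
\[
(2M)^{-C_p}|A'|\leq|A\cap V|\leq|V|\leq|A'| .
\]
Both assertions follow if $\epsilon_1$ is small in terms of $\epsilon$ and $p$, and $|B|$ is large. \eop

\noindent{\bf Proof of Theorem \ref{integers}.} Take $\epsilon_1=1/(4k)$. We use the pigeonhole argument of \cite{CRS}. For some $s$ the set $X=A'\cap(s-A')$ has at least $|A'|/M$ elements. On $X^k$ the map
\[
(x_1,\dots,x_k)\mapsto(x_{i+1}-x_i-x_1)_{1\leq i<k}
\]
takes at most $(M^3|A'|)^{k-1}<|X|^k$ values. So two distinct tuples $x,x'$ have the same image. Then $x_i-x_i'=id$ for every $i$, where $d=x_1-x_1'\neq0$. The numbers $s+id=x_i+(s-x_i')$ lie in $A+A$. \eop

\section{Examples}

Let $B$ be the set of unit vectors in $\Z^r$. The sets below can be moved to $\Z$ by reading the coordinates as digits in a large base.

Take integers $L\geq1$ and $M\geq2$, and let $r=1+M+\dots+M^L$. Let $A$ consist of the vectors which have exactly $n_t=M^{L-t}$ coordinates equal to $t$, for $t=0,\dots,L$. Raising one coordinate from $t$ to $t+1$ gives a set of $|A|n_t/(n_{t+1}+1)$ vectors, where $n_{L+1}=0$. Therefore
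\[
|A+B|\leq(LM+1)|A| .
\]

As in Behrend's construction, $A$ lies on a sphere, so it has no 3-term progression. With $M=2$ we get progression-free sets of integers for which
\[
|A+B|\leq(2\log_2|B|+1)|A| .
\]
So Theorem \ref{cap} is false over the integers, and $A+A$ cannot be replaced by $A$ in Theorem \ref{integers}. By \cite{KM} and \cite{RU}, every $A'\subset A$ of size at least $|B|^{1/2}$ has $|A'+A'|/|A'|\geq\exp((\log|B|)^{c'})$, for an absolute $c'>0$ and large $|B|$. Hence the factor $|A'|^\epsilon$ in Theorem \ref{main} cannot be replaced by a power of $|A+B|/|A|$.

If instead $L$ is fixed and $M$ is large, then $|A+B|\leq(L+1)|B|^{1/L}|A|$, while $A+A\subset\{0,\dots,2L\}^r$ has no progression of $2L+2$ terms. So the exponent $c$ in Theorem \ref{integers} has to be $O(1/k)$, and in Theorem \ref{main} it has to tend to zero with $\epsilon$.

Finally, let $A=\{0,1\}^r$. Half of the pairs in $A\times B$ have their sum in $A$. But $A+A$ has no 4-term progression, and $A$ has no 3-term progression even modulo 3. Thus the full sumset is needed in Theorems \ref{main}, \ref{cap} and \ref{integers}.

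Our method does not settle the following question.

\begin{problem}
Let $A,B\subset\Z$ be nonempty, with $|A+B|\leq K|A|$. If $|B|$ is large in terms of $K$ and $k$ only, must $A$ contain a $k$-term arithmetic progression?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AR} E. Ar{\i}kan, Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels, \emph{IEEE Trans. Inform. Theory} 55 (2009), 3051--3073.

\bibitem{BSZ} A. Balog and E. Szemer\'edi, A statistical theorem of set addition, \emph{Combinatorica} 14 (1994), 263--268.

\bibitem{CO} A. Cohen, Moderate-doubling sets in $\F_2^n$ intersect subspaces, preprint, 2025.

\bibitem{CLP} E. Croot, V. F. Lev and P. P. Pach, Progression-free sets in $\Z_4^n$ are exponentially small, \emph{Ann. of Math.} 185 (2017), 331--337.

\bibitem{CRS} E. Croot, I. Z. Ruzsa and T. Schoen, Arithmetic progressions in sparse sumsets, in \emph{Combinatorial Number Theory}, de Gruyter, 2007, 157--164.

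\bibitem{EG} J. S. Ellenberg and D. Gijswijt, On large subsets of $\F_q^n$ with no three-term arithmetic progression, \emph{Ann. of Math.} 185 (2017), 339--343.

\bibitem{FR} G. A. Freiman, \emph{Foundations of a Structural Theory of Set Addition}, Amer. Math. Soc., 1973.

\bibitem{GO} W. T. Gowers, A new proof of Szemer\'edi's theorem for arithmetic progressions of length four, \emph{Geom. Funct. Anal.} 8 (1998), 529--551.

\bibitem{G1} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025), 515--549.

\bibitem{G2} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

\bibitem{HRSV} D. Hammer, A. Romashchenko, A. Shen and N. Vereshchagin, Inequalities for Shannon entropy and Kolmogorov complexity, \emph{J. Comput. System Sci.} 60 (2000), 442--464.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.

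\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, \emph{Proc. 64th IEEE FOCS} (2023), 933--973.

\bibitem{PL} H. Pl\"unnecke, Eine zahlentheoretische Anwendung der Graphentheorie, \emph{J. Reine Angew. Math.} 243 (1970), 171--183.

\bibitem{RU} I. Z. Ruzsa, Arithmetical progressions and the number of sums, \emph{Period. Math. Hungar.} 25 (1992), 105--111.

\bibitem{SO} J. Solymosi, Arithmetic progressions in sets with small sumsets, \emph{Combin. Probab. Comput.} 15 (2006), 597--603.

\bibitem{SZ} E. Szemer\'edi, On sets of integers containing no $k$ elements in arithmetic progression, \emph{Acta Arith.} 27 (1975), 199--245.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge Univ. Press, 2006.

\end{thebibliography}

\end{document}
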